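\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Aspherical $PD_3$-pairs with 2-dimensional spines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an orientable aspherical $PD_3$-pair with non-empty boundary
is homotopy equivalent to a compact 3-manifold if and only if
its ambient space is homotopy equivalent to a 2-complex.
This gives an algebraic characterization of the groups of classical knots.
There is a parallel result for $PD_3$-groups with infinite abelianization.
\end{abstract}

\keywords{deficiency, hierarchy, knot group, malnormal, $PD_3$-pair}

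\subjclass{57P10, 57K30, 20J05}

\maketitle

Every aspherical $PD_2$-pair is homotopy equivalent to a compact surface
\cite{EM,EL}.
The corresponding question in dimension 3 goes back to Wall,
and amounts to asking for an algebraic characterization of the groups
of aspherical 3-manifolds. (See \cite{Wa04,Hi}.)
The answer is known to be positive under hypotheses which provide a
fibration or a geometry.
This is so for $PD_3$-groups with an infinite cyclic normal subgroup \cite{Bo},
and for groups and pairs which map onto $\Z$ with finitely generated kernel
(see \cite{Hi,BKK}).
The case of word hyperbolic $PD_3$-groups is covered by the recently announced
proof of Cannon's Conjecture \cite{OA1}.

When the boundary is non-empty one would like to construct a Haken hierarchy.
This programme was set out by Kapovich and Kleiner, who identified the first step,
finding a surface along which to cut, as the main obstacle \cite{KK}.
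They showed that one-ended subgroups of infinite index in a $PD_3$-group
contain surface groups, provided that they are of type $FP_2$.
Two difficulties remain.
The subgroups which arise are only known to be finitely generated,
and the surfaces obtained need not be embedded.

We shall carry out this programme for all orientable aspherical pairs
whose ambient space is homotopy equivalent to a 2-complex.
Since compact 3-manifolds with boundary have 2-dimensional spines,
we obtain a necessary and sufficient condition
(Theorem \ref{main} and Corollary \ref{spine} below):

{\it An orientable aspherical $PD_3$-pair $(P,\partial P)$ with $\partial P$
non-empty is homotopy equivalent to a compact $3$-manifold pair
if and only if $P$ is homotopy equivalent to a $2$-complex.}

The 2-complex may be infinite.
We do not assume that the group is finitely presentable, coherent,
residually finite or locally indicable; these properties are consequences.
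Similarly, an orientable $PD_3$-group which maps onto $\Z$ is a 3-manifold group
if and only if the kernel has geometric dimension 2.
We also deduce a counterpart for knots in $S^3$ of Kervaire's
characterization of high-dimensional knot groups \cite{Ke}:
a group $\pi$ is the group of a non-trivial classical knot if and only if
it has a presentation of deficiency 1 and a subgroup $T\cong\Z^2$
such that $(\pi,T)$ is an orientable $PD_3$-pair and some element of $T$
normally generates $\pi$.

The surfaces are found by playing two uses of $\ell^2$-homology against each other.
If a finitely generated subgroup has no $\ell^2$-homology in degree 2
then a tower argument and a theorem of Jaikin-Zapirain and Linton \cite{JL}
show that it is $FP_2$.
If it has such homology then duality provides derivations,
whose zero sets are malnormal,
and we can show that the relevant malnormal subgroups are $FP_2$
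by counting tracks.
(The first case is the only point at which we need the 2-complex.)
An embedded surface is then found in the frontier of a region
cut out by translates of the immersed ones.

Conventions and quoted results are collected in \S1.
In \S2 we describe the second homology of a subgroup in terms of
the Cayley graph of the ambient group,
and in \S3 we give the criterion for a subgroup to be $FP_2$.
The counting lemma of \S4 is applied to malnormal subgroups in \S5.
The embedded surface is constructed in \S6, and in \S7 we cut along it.
The main result is in \S8.
The final section treats deficiency and knot groups,
and says what is left open.

\section{preliminaries}

All $PD_3$-pairs and $PD_3$-groups shall be orientable.
Thus a {\it $PD_3$-pair\/} $(P,Y)$ is a CW-pair with $P$ connected and $Y$
a closed oriented surface, possibly empty,
together with a class $[P]\in H_3(P,Y;\Z)$ with boundary $[Y]$ such that
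cap product gives isomorphisms $H^i(P;M)\cong H_{3-i}(P,Y;M)$ for all
local coefficient systems $M$.
We then also have $H^i(P,Y;M)\cong H_{3-i}(P;M)$.
No finiteness condition is imposed \cite[\S1]{Wa04}.
The pair is {\it aspherical\/} if $P$ is aspherical,
and is {\it realizable\/} if it is homotopy equivalent to a compact 3-manifold pair.
A group $G$ is a {\it $PD_3$-group\/} if $(K(G,1),\emptyset)$ is a $PD_3$-pair.
Such a group is torsion free, of type $FP$ and has one end.
Its subgroups of finite index are $PD_3$-groups,
and its subgroups of infinite index have cohomological dimension
$c.d.\leq2$ \cite{St}.
A {\it surface group\/} is the fundamental group of a closed, orientable,
aspherical surface.

``One-ended'' shall always include ``finitely generated''.
An infinite finitely generated group $H$ is one-ended if and only if
$H^1(H;F)=0$ for one, and hence every, non-zero free module $F$.
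By the theorems of Grushko and Stallings,
a finitely generated torsion free group is a free product of a free group and
finitely many one-ended groups.
Hence for any torsion free group $H$ the images of the groups $H_2(L;\Z)$,
with $L\leq H$ one-ended, generate $H_2(H;\Z)$.
Free factors of $FP_2$ groups are $FP_2$.
More generally, if the edge groups and the fundamental group of a finite graph of
groups are $FP_2$ then so are the vertex groups \cite[Proposition 2.13]{Bi}.

The next lemma is a well known variant of a result of
Bieri and Strebel \cite{BS}.

\begin{lemma}
\label{approx}
Let $G$ be an $FP_2$ group which is the fundamental group of a finite graph of groups.
Then the edge and vertex groups may be replaced by finitely generated subgroups,
containing any given finite subsets, without changing the fundamental group.
\end{lemma}

\begin{proof}
Choose a graph of finitely generated subgroups, containing the given subsets,
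whose fundamental group $G_0$ maps onto $G$, and let $R_0$ be the kernel.
Suppose that an element of one of the original edge groups lies in the chosen
subgroup at one end of its edge.
We may adjoin it to the chosen edge subgroup and to the subgroup at the other end.
This move replaces $G_0$ by a quotient.
By the normal form theorem, any element of $R_0$ can be killed by finitely many moves.
Now $R_0/[R_0,R_0]$ is a finitely generated $\Z[G]$-module, since $G$ is $FP_2$,
and so after finitely many moves the kernel is perfect.
It is also free, since it acts freely on the Bass--Serre tree.
Hence it is trivial.
\end{proof}

We write $A^*$ for the complement of a subset $A$.
The {\it corners\/} of two subsets $A$ and $B$ are
$A\cap B$, $A\cap B^*$, $A^*\cap B$ and $A^*\cap B^*$,
and the subsets are {\it nested\/} if some corner is empty.
Let $\mathcal{A}$ be a $G$-invariant family of pairwise nested non-empty subsets of
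a $G$-set $Z$ which is closed under complementation,
and such that any two points are separated by only finitely many members.
Then there is a $G$-tree and an equivariant map from $Z$ to its vertex set such that
taking preimages of half-trees gives a bijection from the oriented edges to
$\mathcal{A}$ \cite[\S II.1]{DD}.
We shall call this the {\it tree of\/} $\mathcal{A}$.

Let $G$ be a finitely generated group, acting on the left of a Cayley graph $X$.
If $A\subseteq G$ then $\delta A$ is the set of edges joining $A$ to $A^*$,
and if $f$ is a function on $G$ then $df(x,y)=f(y)-f(x)$ for each edge $(x,y)$.
A set of vertices or edges is {\it $H$-finite\/} if it meets only finitely many
orbits of the subgroup $H$,
or equivalently if it lies within a bounded distance of $H$.
An $H$-invariant set $A\subseteq G$ is {\it $H$-almost invariant\/}
if $\delta A$ is $H$-finite,
and is then {\it non-trivial\/} if neither $A$ nor $A^*$ is $H$-finite.

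If $G$ acts without inversions on a tree with base vertex $v$,
and $e$ is an oriented edge, let
\[
A_e=\{g\in G\mid e\text{ points towards }gv\}.
\]
This set is $G_e$-almost invariant, and changing $v$ changes it by a $G_e$-finite set.
It is non-trivial if $e$ lies on the axis of an element of $G$.

A non-trivial almost invariant set $B$ {\it crosses\/} a non-trivial
$H$-almost invariant set $A$ if none of their corners is $H$-finite.
We shall use two results of Scott and Swarup \cite[Theorems 2.8 and 2.5]{SS}.
Their {\it Splitting Theorem\/} asserts that if $H$ is finitely generated and $A$
is crossed by none of its translates then $G$ splits non-trivially
over a subgroup commensurable with $H$.
Their {\it Compatibility Theorem\/} asserts that if finitely many splittings of $G$
over finitely generated subgroups are given, and no two of the associated sets $A_e$
cross, then all of the splittings may be obtained
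by collapsing edges in a single $G$-tree.

\section{the sides of a subgroup}

In \S2--\S6, $G$ shall be a $PD_3$-group.
Let $H$ be a subgroup of infinite index,
and let $X_r(H)$ be the subgraph of $X$ spanned by the vertices at distance $>r$
from $H$.
Its components fall into finitely many $H$-orbits,
and if $C$ is a component, with stabilizer $H_C$, then $\delta C$ is $H_C$-finite.
A component is {\it deep\/} if it is not $H$-finite.
Let $\E_r(H)$ be the set of deep components.
The complement of their union is $H$-finite,
and the natural maps $\E_{r+1}(H)\to\E_r(H)$ are onto.
We shall call the elements of $\E(H)=\varprojlim\E_r(H)$ the {\it sides\/} of $H$.
They do not depend on the generating set.
If $L\leq H$ there is an $L$-equivariant map $\E(H)\to\E(L)$.
Let $\Delta_r$ be the kernel of the augmentation $\Z[\E_r(H)]\to\Z$.

\begin{lemma}
\label{H2}
Let $M$ be a left $\Z[H]$-module.
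Then $H_2(H;M)$ is naturally isomorphic to the group of functions $f:G\to M$
such that $df$ is $H$-equivariant and has $H$-finite support,
modulo the constants and the equivariant functions with $H$-finite support.
Evaluation on deep components gives an isomorphism
$H_2(H;M)\cong\varinjlim Hom_H(\Delta_r,M)$.
\end{lemma}

\begin{proof}
The induced module $M'$ consists of the equivariant functions $G\to M$ with
$H$-finite support, with $G$ acting by right translation.
We have $H_2(H;M)\cong H_2(G;M')\cong H^1(G;M')$,
by Shapiro's Lemma and Poincar\'e duality.
The derivations $G\to M'$ are the maps
$g\mapsto(x\mapsto f(xg)-f(x))$, with $f$ as in the statement.
This proves the first assertion.

For large $r$ such a function $f$ is constant on each component of $X_r(H)$,
and so defines an $H$-homomorphism $\Delta_r\to M$.
If this is 0 we may subtract a constant to make $f$ vanish on all deep components,
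and then $f$ is equivariant and has $H$-finite support.
Conversely, since $H$ acts freely on $G$ there is an $H$-equivariant map
$\lambda:G\to\E_r(H)$ which sends each point of a deep component to that component.
A homomorphism $\psi:\Delta_r\to M$ is then realized by
$f(x)=\psi(\lambda(x)-\lambda(1))$.
\end{proof}

In these terms the homomorphism $H_2(L;\Z)\to H_2(H;\Z)$ induced by an inclusion
$L\leq H$ sends $df$ to the locally finite sum $\sum_{h\in H/L}h\,df$.
The characteristic function $1_A$ of a non-trivial $H$-almost invariant set
represents a non-zero element of $H_2(H;\Z)$.

The following result is due to Kapovich and Kleiner \cite{KK}.
We give a short proof of the version that we need.

\begin{lemma}
\label{core}
Let $H$ be a one-ended $FP_2$ subgroup of infinite index in $G$.
Then $\E(H)=\E_r(H)$ for large $r$, there are at least two sides,
and the stabilizer of each side is a surface group.
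If $H$ is virtually a surface group then it has exactly two sides,
and it fixes them if and only if it is a surface group.
\end{lemma}

\begin{proof}
The group $H$ is $FP$ and $c.d.H=2$.
Hence $D=H^2(H;\Z[H])$ is non-zero, and $H_2(H;M)\cong Hom_H(D,M)$, naturally in $M$.
By Lemma \ref{H2} this functor is the increasing union of the subfunctors
$Hom_H(\Delta_r,-)$.
For large $r$ the subfunctor contains the identity of $D$,
and so is the whole functor.
Thus the $\Delta_r$ and the $\E_r(H)$ stabilize,
and $H$ is a duality group of dimension 2 with dualizing module $\Delta_r$.
This means that $H$ and the stabilizers of its sides form an
orientable $PD_3$-pair of groups \cite[\S4 and \S6]{BE}.
The stabilizers are therefore orientable $PD_2$-groups, and so are surface groups
\cite{EM,EL}.
If $H$ is virtually a surface group then $D$ is infinite cyclic,
and $H$ acts on it through the orientation character.
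\end{proof}

A {\it half-space\/} for a surface group $S<G$ is a non-trivial
$S$-almost invariant set $C$.
For large $r$ it contains one of the two deep components of $X_r(S)$,
and differs from it by an $S$-finite set.
Half-spaces $C$ for $S$ and $C'$ for $S'$ are {\it parallel\/} if $S$ and $S'$ are
commensurable and $C$ and $C'$ differ by an $S$-finite set.
If $H$ is as in Lemma \ref{core} then each $C\in\E_r(H)$ is a half-space for $H_C$,
for large $r$.
These are the {\it peripheral half-spaces\/} of $H$.

We shall say that a subgroup $H$ {\it avoids\/} a half-space $C$ for $S$ if
$H\cap C$ is $S$-finite.
Since $\delta C$ is $S$-finite, it is enough that $Hx\cap C$ be $S$-finite for
one $x\in G$, and then every $H$-finite set meets $C$ in an $S$-finite set.

\begin{lemma}
\label{avoid}
Suppose that $H$ avoids a half-space $C$ for $S$.
Then for each $r$ one component of $X_r(H)$ contains all but an $S$-finite
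subset of $C$.
If $H$ is a surface group then $S$ avoids a half-space for $H$,
and this half-space does not cross $C$.
\end{lemma}

\begin{proof}
For large $s$ the deep component of $X_s(S)$ in $C$ lies in $X_r(H)$.
It is connected, which gives the first assertion.
If $H$ is a surface group it follows that this component misses some
half-space $C'$ for $H$.
Hence $C\cap C'$ is $S$-finite.
Since the component contains a coset $Sx$, we see that $S$ avoids $C'$.
\end{proof}

Two surface groups in $G$ are {\it linked\/} if neither avoids a half-space
for the other.
By the lemma it is enough to check this in one direction.
If $A_e$ is a half-space for $G_e$, arising from an action on a tree,
then a finitely generated subgroup $H$ avoids neither $A_e$ nor $A_e^*$
if and only if $e$ lies on the axis of an element of $H$.
(If $e$ lies on no such axis then $H$ preserves a subtree on one side of $e$.)

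\section{a finiteness criterion}

Let $H$ be a non-trivial subgroup of infinite index in $G$,
and take $M=\ell^2(H)$ in Lemma \ref{H2}.
On composing with evaluation at $1\in H$,
we see that the elements of $H_2(H;\ell^2(H))$ are represented by
functions $f:G\to\C$ such that $df$ is square summable and has $H$-finite support.
The constants and the square summable functions with $H$-finite support represent 0.

\begin{lemma}
\label{l2}
Let $f$ be such a function.
If $f-c$ is square summable on some coset $Hx$, for some constant $c$,
then $f$ represents $0$.
In particular, if $H$ fixes one of its sides then $H_2(H;\ell^2(H))=0$.
\end{lemma}

\begin{proof}
We may assume that $c=0$.
Since $df$ is square summable, $f$ is square summable on every $H$-finite set.
For large $r$ it is constant on each deep component $C$ of $X_r(H)$.
Since $G$ has one end, $\delta C$ is infinite,
and so $C$ has an infinite subset which is $H$-finite.
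Hence $f$ vanishes on $C$.
Therefore $f$ is square summable, with $H$-finite support.
If $H$ fixes a side then every representative is constant on an $H$-invariant
component, and hence on a coset.
\end{proof}

A group has {\it geometric dimension\/} $\leq2$ if it is the fundamental group of
an aspherical 2-complex.
It is {\it locally indicable\/} if each non-trivial finitely generated subgroup
maps onto $\Z$.
We shall say that a group is {\it admissible\/} if it has a normal subgroup of
geometric dimension $\leq2$ with locally indicable quotient.
Subgroups of admissible groups are admissible.
We use this class because it also contains the doubles that we shall need.

The next proof uses towers of infinite cyclic covers, as introduced by Howie \cite{Ho},
and an observation of Adams \cite{Ad}.
The same obstruction, for local systems of rank 1, is used in \cite{OA2}.
(See also \cite{Iv}.)

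\begin{lemma}
\label{tower}
Let $H$ be a finitely generated admissible group such that $c.d.H\leq2$ and
$H_2(H;\ell^2(H))=0$.
Then $H$ is $FP_2$.
\end{lemma}

\begin{proof}
A finitely generated, locally indicable group of cohomological dimension 2 whose
second $L^2$-Betti number is 0 is $FP_2$ \cite[Theorem 1.2]{JL}.
Thus it suffices to show that $H$ is locally indicable.

Suppose that $L\leq H$ is non-trivial and finitely generated,
and that $H^1(L;\Z)=0$.
Then $L$ has trivial image in every locally indicable group,
and so $L=\pi_1(Z)$ for some aspherical simplicial 2-complex $Z$.
The module induced from $\ell^2(L)$ embeds in $\ell^2(H)$,
and $H_2(H;-)$ is left exact.
Hence $H_2(Z;\ell^2(L))=0$.

There is a finite connected complex $K$ with $H^1(K;\Z)=0$ and a simplicial map
$K\to Z$ which is onto on fundamental groups.
Let $Z_0$ be its image.
If $H^1(Z_i;\Z)\not=0$ we lift the map $K\to Z_i$ to a connected infinite cyclic
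cover of $Z_i$, and let $Z_{i+1}$ be the image of the lift.
The map $Z_{i+1}\to Z_i$ is onto, but is not an isomorphism,
since the cover has no section.
No $Z_i$ has more simplices than $K$,
and so we reach a finite complex $Z_n$ with $H^1(Z_n;\Z)=0$.
Thus $\chi(Z_n)\geq1$.

Give all of these complexes the local system pulled back from $\ell^2(L)$.
The absence of non-zero 2-cycles is inherited by subcomplexes.
It is also inherited by infinite cyclic covers.
For the chain groups of the cover are free $\C[t,t^{-1}]$-modules,
and if we divide a non-zero cycle by the highest possible power of $t-1$
and then set $t=1$ we obtain a non-zero cycle in the base.
Hence $H_2(Z_n;\ell^2(L))=0$.
Since $\pi_1(Z_n)$ maps onto the infinite group $L$,
the von Neumann dimension of $H_0(Z_n;\ell^2(L))$ is also 0.
The $L^2$-Euler characteristic formula \cite{Lu} now gives $\chi(Z_n)\leq0$,
which is a contradiction.
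\end{proof}

\begin{cor}
\label{fixed side}
Let $G$ be admissible, and let $L$ be a finitely generated subgroup of $H$
which fixes a side of $H$.
Then $L$ is $FP_2$.
If $L$ is one-ended then it is a surface group.
\end{cor}

\begin{proof}
The group $L$ fixes the image of the given side in $\E(L)$.
Thus we may apply Lemmas \ref{l2}, \ref{tower} and \ref{core}.
\end{proof}

\section{counting tracks}

Since $G$ is $FP_2$, we may choose the generating set so that every 1-cycle in $X$
is a sum of triangles.
We shall do so in this section and the next.
If $A\subseteq G$ then each triangle has either two edges or none in $\delta A$.
A {\it track\/} of $A$ is an equivalence class of edges of $\delta A$ under the
relation generated by lying in a common triangle.
The restriction of $d1_A$ to a track vanishes on all cycles, and so is a coboundary.
On reducing {\it mod\/} $(2)$ we see that each track has the form $\delta B$.

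The next lemma is a form of the Kneser--Dunwoody bound \cite{Du}.
Let $h=h(G)$ be the number of $G$-orbits of oriented edges and ordered triangles in $X$.

\begin{lemma}
\label{count}
Let $\mathcal{A}$ be a $G$-invariant family of pairwise nested subsets of $G$ such that
each edge lies in $\delta A$ for only finitely many $A\in\mathcal{A}$.
Then the tracks of the members of $\mathcal{A}$ fall into at most $h$ orbits.
\end{lemma}

\begin{proof}
We may assume that $\mathcal{A}$ is closed under complementation.
For each edge $(a,b)$ the members which contain $a$ but not $b$ form a finite chain.
If this is non-empty, assign to $(a,b)$ the track through this edge of the largest member.
To an ordered triangle $(a,b,c)$ assign the track through $(a,b)$ of the largest
member which contains $a$ but neither $b$ nor $c$, if there is one.
We claim that every track $\theta$ is assigned to some edge or triangle.

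Orient the edges of $\theta$ away from a member of which it is a track,
and let $A$ be the largest member which has $\theta$ as a track, with this orientation.
If $\theta$ is not assigned to an edge then $A$ has a successor $A_{ab}$ in the
chain of each $(a,b)\in\theta$.
If $(a,c)$ and $(b,c)$ are edges of $\theta$ in one triangle then $A_{ac}=A_{bc}$,
since each is the least member which properly contains $A$ and omits $c$.
If $(a,b)$ and $(a,c)$ are such edges and $\theta$ is not assigned to $(a,b,c)$ then
some member properly containing $A$ omits both $b$ and $c$,
and so $A_{ab}=A_{ac}$.
Thus if the claim fails the successors all agree.
Their common value has $\theta$ as a track, contrary to the choice of $A$.
\end{proof}

\begin{lemma}
\label{Haken}
Suppose that $G$ acts without inversions on a tree, and that the edge stabilizers
are surface groups.
Then those sets $A_e$ which are half-spaces fall into at most $2h$ orbits of
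parallelism classes.
\end{lemma}

\begin{proof}
The sets $A_e$ satisfy the hypotheses of Lemma \ref{count}.
Suppose that $A_e$ is a half-space for $S=G_e$.
Each track $\theta$ of $A_e$ is $S_\theta$-finite,
and the non-zero class of $1_{A_e}$ in $H_2(S;\Z)$ is a sum of classes
from the groups $H_2(S_\theta;\Z)$.
Subgroups of infinite index in $S$ are free,
and so some $S_\theta$ has finite index in $S$.
It also has finite index in $G_\theta$, since $G$ acts freely on the edges of $X$.
Thus $\theta$ determines the commensurability class of $S$,
and so determines $A_e$ up to parallelism and complementation.
\end{proof}

\section{malnormal subgroups}

In this section and the next we assume that $G$ is admissible.
A subgroup $Q$ is {\it malnormal\/} if $Q\cap gQg^{-1}=1$ for all $g\notin Q$.
The proof of nesting in the next theorem is Kropholler's corner argument \cite{Kr}.

\begin{theorem}
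\label{malnormal}
Let $Q$ be a malnormal subgroup of $G$ which is a directed union of one-ended
subgroups.
Then $Q$ is $FP_2$.
\end{theorem}

\begin{proof}
We may assume that $Q\not=G$, and then $Q$ has infinite index.
By malnormality, if $Z$ and $Z'$ are $Q$-finite and $g\notin Q$ then
$Z\cap gZ'$ is finite.
If $F$ is a free $\Z[Q]$-module then $H^1(Q;F)=0$,
since a derivation is inner on each one-ended subgroup,
and is there given by a unique element of $F$.

Fix $r$, and let $\lambda:G\to\E_r(Q)$ be as in the proof of Lemma \ref{H2}.
Let $F$ be the group of $Q$-equivariant functions $G\setminus Q\to\Z[\E_r(Q)]$
with $Q$-finite support.
Right translation by $Q$ permutes the cosets $Qx\not=Q$ freely,
and so makes $F$ a free $\Z[Q]$-module.
Hence the derivation $q\mapsto(x\mapsto\lambda(xq)-\lambda(x))$ is inner.
Thus there is a $Q$-equivariant function $\mu$ on $G\setminus Q$ which is constant on
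each coset $xQ$ and agrees with $\lambda$ outside a $Q$-finite set.
Since $xQ$ meets this set in finitely many points,
$\mu(x)$ is a deep component, which contains all but finitely many points of $xQ$.

For $C\in\E_r(Q)$ let $A_C=\mu^{-1}(C)$.
This is a non-empty union of cosets $xQ$, and misses $Q$.
For fixed $r$ the sets $A_C$ are disjoint, and the union of the $\delta A_C$ is
$Q$-finite.
If $C\in\E_r(Q)$ and $C'\in\E_{r'}(Q)$ then $A_C$ and $gA_{C'}$ are nested.
This is clear if $g\in Q$.
Otherwise let $B$ be whichever of $A_C$ and its complement misses $gQ$,
and let $B'$ be whichever of $gA_{C'}$ and its complement misses $Q$.
The points of $B'$ within a given distance of $Q$ lie within that distance of
$\delta B'$, and so are finite in number.
Hence only finitely many edges of $\delta B$ meet $B'$.
Similarly, only finitely many edges of $\delta B'$ meet $B$.
Therefore $\delta(B\cap B')$ is finite.
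Since $G$ has one end and $B\cap B'$ misses $Q$, this corner is finite.
As it is a union of cosets $xQ$, it is empty.

Lemma \ref{count} applies to the translates of the $A_C$ with $r$ in any finite range.
Hence the tracks of all of the $A_C$, for all $r$, lie in finitely many $G$-orbits.
If $\theta$ is infinite and both $\theta$ and $g\theta$ are $Q$-finite then $g\in Q$.
So the infinite tracks of the $A_C$ lie in finitely many $Q$-orbits,
and all miss $X_s(Q)$, for some $s$.
The finite tracks are the coboundaries of finite sets of bounded diameter.
Let $r\geq s$ and $C\in\E_r(Q)$.
A path in $X_s(Q)$ whose endpoints are sufficiently far from $Q$
crosses each track of $A_C$ an even number of times,
and so has both endpoints or neither in $C$.
It follows that $\E_r(Q)\to\E_s(Q)$ is injective.
Thus $\E(Q)=\E_s(Q)$.

Now consider the tree of the family of translates of the sets $A_C$ and $A_C^*$,
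for $C\in\E_s(Q)$.
There are finitely many orbits of edges.
The vertex determined by $1\in G$ has stabilizer $Q$.
An element which preserves $\{A_C,A_C^*\}$ preserves the infinite $Q$-finite set
$\delta A_C$, and so is in $Q$.
Hence there are no inversions, and the edge groups are the groups $Q_C$.
Each of these fixes a side of $Q$,
and so its finitely generated subgroups are $FP_2$, by Corollary \ref{fixed side}.
By Lemma \ref{approx}, every finite subset of $Q$ lies in an $FP_2$ subgroup of $Q$.
On passing to free factors, we see that $Q$ is the union of an increasing sequence of
one-ended $FP_2$ groups $Q_n$.

The group $Q_C\cap Q_n$ fixes a side of $Q_n$,
and so is a subgroup of a surface group, by Lemma \ref{core}.
If $Q$ has more than one side then $C$ is a non-trivial $Q_C$-almost invariant set,
and so $H_2(Q_C;\Z)\not=0$.
If it has only one side then $Q_C=Q$.
In either case $Q_C\cap Q_n$ is not free, for large $n$.
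Thus $Q_C$ is the union of a chain of surface groups, each of finite index in the next.
The chain stabilizes.
(If the genus is at least 2 this follows from the Euler characteristic.
Otherwise $Q_C$ is abelian of rank 2 and $c.d.Q_C\leq2$, so it is finitely generated.)
Hence the edge groups are surface groups, and the vertex group $Q$ is $FP_2$.
\end{proof}

Derivations with values in $\ell^2(G)$ are a source of malnormal subgroups.
This observation is due to Peterson and Thom \cite{PT},
and was applied to splitting problems by Kar and Niblo \cite{KN}.
Let $M$ be a $G$-module in which no non-trivial element of $G$ fixes a non-zero vector.
If $b:G\to M$ is a derivation,
let $\K(b)$ be the set of one-ended subgroups of $G$ on which $b$ is inner.
This set is closed under conjugation.

\begin{lemma}
\label{hull}
Each member of $\K(b)$ lies in a maximal member $Q$.
This is malnormal and $FP_2$, and contains every member which meets it non-trivially.
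\end{lemma}

\begin{proof}
Let $H\in\K(b)$.
Let $H^+$ be the subgroup generated by $H$ and either a member $H'$ of $\K(b)$ with
$H\cap H'\not=1$ or an element $g$ with $H\cap gHg^{-1}\not=1$.
Let $c$ be either $b|_{H^+}$ or any derivation from $H^+$ to $\Z[G]$.
After subtracting an inner derivation we may assume that $c|_H=0$.
In the first case $c|_{H'}$ is the inner derivation given by a vector fixed by
$H\cap H'$, and so is 0.
In the second case $kg=gk'$ for some non-trivial $k,k'\in H$,
so $kc(g)=c(g)$ and $c(g)=0$.
Hence $H^+$ is one-ended and $b$ is inner on $H^+$.

It follows that the members of $\K(b)$ which contain $H$ form a directed family,
whose union $Q$ is malnormal and contains every member which meets it non-trivially.
It is $FP_2$, by Theorem \ref{malnormal}.
In particular it is finitely generated, and so belongs to the family.
\end{proof}

Let $\phi:G\to\Z$ be an epimorphism, with kernel $N$.
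A set is $N$-finite if and only if $\phi$ is bounded on it.
If $f:G\to\C^d$ and $df$ is square summable then $b_f(g)(x)=f(xg)-f(x)$ defines a
derivation $b_f:G\to\ell^2(G)^d$, for the action by right translation.

\begin{lemma}
\label{test}
There is a function $f:G\to\C^d$, for some $d$, such that
$df$ is square summable and has $N$-finite support,
and such that every finitely generated subgroup of $N$ on which $b_f$ is inner is $FP_2$.
\end{lemma}

\begin{proof}
Suppose not.
Let $f_0=0$, and suppose that functions $f_0,\dots,f_{n-1}$ from $G$ to $\C$ have been
chosen, with each $df_i$ square summable and of $N$-finite support.
Let $b_n=(b_{f_0},\dots,b_{f_{n-1}})$.
On passing to a free factor, we find a subgroup $J_n\leq N$ in $\K(b_n)$
which is not $FP_2$.
By Lemma \ref{tower} we may choose $f_n$ to represent a non-zero element of
$H_2(J_n;\ell^2(J_n))$.
Then $b_{f_n}$ is not inner on $J_n$, by Lemma \ref{l2}.

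Let $Q_n$ be the maximal member of $\K(b_n)$ containing $J_n$.
If $n\geq2$ then $Q_n\not=G$, and so $Q_n$ has infinite index.
If $2\leq i<j$ then any conjugate of $Q_j$ which meets $Q_i$ non-trivially
is contained in $Q_i$, by Lemma \ref{hull}.
It is a proper subgroup, since $b_{f_i}$ is inner on it.

Let $C$ and $C'$ be peripheral half-spaces of two conjugates $Q$ and $Q'$ of such groups,
with stabilizers $S$ and $S'$.
If $Q'\leq Q$ then $S'$ avoids $C$, and similarly if $Q\leq Q'$.
Otherwise $S\cap S'=1$.
Then $S'$ meets each $S$-finite set in a finite set,
and since it has one end it avoids either $C$ or $C^*$.
Thus no two of these half-spaces cross.
By the Splitting and Compatibility Theorems and Lemma \ref{core},
any finitely many of them are parallel
to sets $A_e$ arising from one $G$-tree whose edge stabilizers are surface groups.
Hence they fall into at most $2h$ orbits of parallelism classes, by Lemma \ref{Haken}.

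Therefore there are indices $2\leq i<j$ such that the peripheral half-spaces of
$Q_i$ and of $Q_j$ determine the same set of orbits.
Each peripheral half-space $C$ of $Q_j$ is then parallel to a peripheral half-space of
a conjugate $Q$ of $Q_i$.
This conjugate meets $Q_j$ non-trivially, and so contains it properly.
By malnormality, $Q$ does not depend on $C$.
Thus $Q$ avoids every peripheral half-space of $Q_j$.
These lie in finitely many $Q_j$-orbits, and cover all but a $Q_j$-finite subset of $G$.
Hence $Q$ is $Q_j$-finite, and so $[Q:Q_j]$ is finite.
This is impossible, since $Q_j$ is an infinite, proper, malnormal subgroup of $Q$.
\end{proof}

\begin{theorem}
\label{engulf}
Every one-ended subgroup $H$ of $N$ is contained in a one-ended $FP_2$ subgroup of $N$.
\end{theorem}

\begin{proof}
On applying Lemma \ref{approx} to $G=N\rtimes\Z$, we see that $G$ is an HNN extension
with base in $N$ and finitely generated edge group $K\leq N$.
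Let $T$ be the Bass--Serre tree, and define the {\it level\/} of the edge $gK$ to be
$\phi(g)$.
The levels of adjacent edges differ by at most 1.
Since $H\leq N$ is finitely generated,
it preserves a subtree on which the level is bounded.

Let $f$ be as in Lemma \ref{test}.
Choose $n>0$ so that the levels in this subtree lie in $[-n,n]$,
and so that $f(xk)=f(x)$ whenever $|\phi(x)|\geq n$ and $k\in H\cup K$.
(It is enough to arrange this for finitely many generators $k$,
and $\phi$ is bounded on the support of $df$.)
Let
\[
\Gamma=\phi^{-1}(4n\Z)\quad\text{and}\quad U=\phi^{-1}([n,3n)+4n\Z).
\]
Right translation by $\Gamma$ preserves $U$,
and so $b_f|_\Gamma=b'+b''$, where $b'$ and $b''$ are derivations with values in
$\ell^2(U)^d$ and $\ell^2(U^*)^d$.
By the choice of $n$, the derivation $b'$ vanishes on $H$.
Lemma \ref{hull}, applied to the admissible $PD_3$-group $\Gamma$,
gives an $FP_2$ subgroup $Q\leq\Gamma$ which contains $H$ and on which $b'$ is inner.

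Suppose that $\phi(g)\equiv2n$ {\it mod\/} $(4n)$.
If $x\in U^*$ then $xg\in U$.
Hence the function $x\mapsto f(xg)$ on $U^*$ is invariant under right translation by
$gKg^{-1}$.
It differs from $f$ by a square summable function,
and so $b''$ is inner on $gKg^{-1}$.
Therefore $b_f$ is inner on $Q\cap gKg^{-1}$,
and all finitely generated subgroups of this intersection are $FP_2$.

Collapse the edges of $T$ whose levels are not congruent to $2n$ {\it mod\/} $(4n)$.
Then $Q$ acts on the resulting tree, with vertex stabilizers in $N$ and
with edge stabilizers the intersections just considered, and $H$ fixes a vertex.
This vertex lies in a $Q$-invariant subtree with finite quotient.
By Lemma \ref{approx}, $H$ lies in a vertex group $L\leq N$ of a decomposition of $Q$
as a finite graph of groups with $FP_2$ edge groups.
Hence $L$ is $FP_2$, and so is the one-ended free factor of $L$ which contains $H$.
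\end{proof}

\section{finding an embedded surface}

We keep the epimorphism $\phi$ and its kernel $N$.
Let $\gamma\in G$ have $\phi(\gamma)>0$,
and let $\sigma$ be an automorphism of $G$ such that $\sigma^2=1$ and $\phi\sigma=\phi$.
We now use a generating set which contains $\gamma$ and is invariant under $\sigma$.

Let $\Omega=\E(N)$.
A point of $\Omega$ is a coherent choice of components of the subgraphs
$\{|\phi|>n\}$, and is {\it upper\/} or {\it lower\/} according to the sign of $\phi$.
Both $G$ and $\sigma$ act on $\Omega$.
Any two points of $\Omega$ are joined by a {\it line}, that is,
by a doubly infinite path whose tails converge to them.
If $\delta A$ is $N$-finite then the components defining $\xi\in\Omega$ are
eventually all in $A$ or all in $A^*$.
We say accordingly that $\xi$ is in $A$ or is in $A^*$.

Let $H\leq N$, and let $C$ be a half-space for a surface group in $N$.
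We shall use two simple observations repeatedly.
\begin{enumerate}
\item[(a)] If $H$ preserves a non-empty subset of $\Omega$ with no point in $C$
then $H$ avoids $C$.
\item[(b)] If $H$ avoids $C$ then all points of $\Omega$ in $C$ have the same image
in $\E(H)$.
\end{enumerate}
For (a), choose $n$ so that $|\phi|\leq n$ on $\delta C$,
and choose $x$ in the component of $\{|\phi|>n\}$ determined by a point of the subset.
Then $Hx\cap C$ is empty.
Observation (b) follows from Lemma \ref{avoid}.

\begin{lemma}
\label{separate}
Let $H\leq N$ and let $A$ be $H$-almost invariant.
There are finitely many one-ended subgroups $L_i\leq H$ such that
if $A$ separates $\xi,\eta\in\Omega$ then $g\xi$ and $g\eta$ have different images in
$\E(L_i)$, for some $i$ and some $g\in H$.
\end{lemma}

\begin{proof}
The class of $1_A$ in $H_2(H;\Z)$ is a finite sum of classes from one-ended subgroups $L_i$.
If these are represented by functions $u_i$ then
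\[
d1_A=dw+\sum_i\sum_{g\in H/L_i}g\,du_i,
\]
where $w$ has $H$-finite support.
Sum both sides along a line from $\xi$ to $\eta$.
Only finitely many terms are non-zero,
the sum of $d1_A$ is $\pm1$, and the sum of $dw$ is 0.
Hence some $gu_i$ takes different values on the two tails of the line.
As $u_i$ is constant on the components of $X_r(L_i)$ for large $r$, the lemma follows.
\end{proof}

In a 3-manifold, embedded incompressible surfaces may be found by compressing the
frontiers of the regions complementary to immersed ones. (Compare \cite{AR}.)
The next proof imitates this construction in $\Omega$.

\begin{theorem}
\label{embedded}
There is a surface group $J\leq N$ which is not linked with any conjugate of $J$ or of
$\sigma(J)$, and which has a half-space $D$ such that $\gamma^k\in D$ and
$\gamma^{-k}\notin D$ for all large $k$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{separate} with $H=N$ and $A=\{\phi>0\}$.
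Its conclusion persists if the $L_i$ are enlarged within $N$,
and so we may assume that they are $FP_2$, by Theorem \ref{engulf}.
Let $\W_0$ consist of the $N$-translates of their peripheral half-spaces
(for one large value of $r$), the images of these under $\sigma$,
and the complements of all of these.
Then any upper point and any lower point of $\Omega$ are separated by a member of $\W_0$.
There are finitely many $N$-orbits of pairs $(C,e)$ with $C\in\W_0$ and $e\in\delta C$.
Hence each edge lies in only finitely many of the sets $\delta C$,
and there is an $n$ such that $|\phi|\leq n$ on all of them.
We may also assume that $|\phi|\leq n$ on the generators.
Let $\W_k=g\W_0$, where $\phi(g)=k$, and let $\W_{\geq k}=\bigcup_{j\geq k}\W_j$.

A {\it $k$-region\/} is an equivalence class of lower points of $\Omega$,
where two points are equivalent if no member of $\W_{\geq k}$ separates them.
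If $R$ is a $k$-region let $\W(R)$ be the set of members of $\W_{\geq k}$
which contain no point of $R$.
Every point of $\Omega\setminus R$ is in some member of $\W(R)$.
The {\it clusters\/} of $R$ are the classes of the equivalence relation on
$\Omega\setminus R$ generated by lying in a common member of $\W(R)$.
We shall say that a subgroup $H\leq N$ is {\it special\/} if it preserves some
$k$-region $R$ and one of its clusters $U$.
Conjugates of special subgroups, and their images under $\sigma$, are special.
By (a) and (b), each cluster of $R$ has just one image in $\E(H)$.
The image of $U$ is fixed by $H$.
Hence one-ended special subgroups are surface groups, by Corollary \ref{fixed side}.

We show next that no two special surface groups $J$ and $J'$ are linked.
Let the corresponding data be $(k,R,U)$ and $(k',R',U')$, where $k\leq k'$.
If $R\subseteq R'$ then $\W(R')\subseteq\W(R)$, and so $U'$ lies in a cluster of $R$.
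Otherwise some member of $\W_{\geq k'}$ contains $R'$ and misses $R$,
and so $R'$ lies in a cluster of $R$.
In either case $J'$ preserves a non-empty subset of $\Omega$ with just one image in $\E(J)$.
By (a), it avoids a half-space for $J$.

It remains to find a special surface group which separates the limits
$\eta^\pm\in\Omega$ of the sequences $\gamma^{\pm k}$.
We need the following claim.

\smallskip
{\it Given $\xi,\eta\in\Omega$, only finitely many $0$-regions have a cluster
which contains exactly one of $\xi$ and $\eta$.}
\smallskip

Let $R$ and $R'$ be distinct regions with this property,
and let $C\in\W_k$ separate them, where $k\geq0$.
It suffices to show that there are only finitely many possibilities for $C$.
One of $C$ and $C^*$ is in $\W(R)$ and the other is in $\W(R')$,
so neither contains both $\xi$ and $\eta$.
Hence $\delta C$ meets a fixed line from $\xi$ to $\eta$,
and there are finitely many possibilities for each $k$.
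Suppose that $k$ is large.
Then $\delta C$ meets the line at a vertex $x$ far out on a tail which converges to an
upper point, say $\eta$.
Let $Z$ be the component of $\{\phi>n\}$ determined by $\eta$,
and let $S$ be the surface group for which $C$ is a half-space.
There are finitely many $G$-orbits of such pairs $(C,x)$, and $S$ is finitely generated.
So the points of $Sx$ may be joined by paths on which $|\phi-k|$ is bounded
independently of $C$ and $x$.
Thus $Sx\subseteq Z$, if $k$ is large enough.
Choose $B,B'\in\W_0$ which contain $R$ and $R'$, respectively, and do not contain $\eta$.
Both miss $Z$, and so $S$ avoids both.
Both contain $\xi$, since $B^*\in\W(R)$ and ${B'}^*\in\W(R')$ contain $\eta$.
By (b), all points of $R\cup R'$ have the same image in $\E(S)$,
contrary to the choice of $C$.
Thus $k$ is bounded, and the claim follows.

Now let $R$ be the 0-region containing $\eta^-$, let $U$ be its cluster containing
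$\eta^+$, and let $H$ be the stabilizer of $(R,U)$ in $N$.
Define an $N$-equivariant map $\lambda:G\to\Omega$ by $\lambda(x)=x\eta^+$ if
$\phi(x)>0$ and $\lambda(x)=x\eta^-$ otherwise, and let $A=\lambda^{-1}(U)$.
Let $(x,y)$ be an edge.
If $\phi<-n$ at both ends then no member of $\W_{\geq0}$ separates $\lambda(x)$ from
$\lambda(y)$.
If $\phi>n$ at both ends then no member of $\W_0$ separates them,
and so they lie in a common member of $\W(R)$.
In neither case is the edge in $\delta A$.
Hence $\delta A$ is $N$-finite.
By the claim, applied to $\lambda(x)$ and $\lambda(y)$,
the elements $g\in N$ such that $(gx,gy)\in\delta A$ lie in finitely many cosets $Hg$.
Therefore $A$ is $H$-almost invariant.

The set $A$ separates $\eta^+$ from $\eta^-$.
By Lemma \ref{separate}, these points have different images in $\E(J)$ for some
one-ended $J\leq H$.
This group is special, and so has the required properties.
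\end{proof}

\section{cutting a pair}

Let $(P,Y)$ be an aspherical $PD_3$-pair with $Y$ non-empty, let $\pi=\pi_1(P)$,
and let $\widetilde{Y}$ be the preimage of $Y$ in the universal cover $\widetilde{P}$.
Let $F$ be a compact connected surface with non-empty boundary.
We shall say that the pair {\it splits along\/} $F$ if there are
\begin{enumerate}
\item a $\pi$-tree $T$, without inversions and with one orbit of edges $\pi e$,
and an isomorphism from the stabilizer $\pi_e$ to $\pi_1(F)$;
\item an equivariant map $p:\widetilde{Y}\to T$ which is transverse to the midpoints of
the edges; and
\item a $\pi_e$-equivariant homeomorphism from $\partial\widetilde{F}$ to the preimage
of the midpoint of $e$.
\end{enumerate}
The preimages of the midpoints then cover a 1-manifold $c\subset Y$,
which is identified with $\partial F$.
The duality argument in the next lemma is that of \cite[Theorem 2.1]{Wa67}.

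\begin{lemma}
\label{cut}
If $(P,Y)$ splits along $F$ then it is homotopy equivalent rel $Y$ to a pair obtained from
one or two aspherical $PD_3$-pairs by attaching $F\times[-1,1]$ along two disjoint
copies of $F$ in their boundaries.
The groups of these pairs are the vertex groups of the splitting.
\end{lemma}

\begin{proof}
We may assume that $p$ sends the complement of the preimage of a collar
$c\times(-1,1)$ to the vertices.
Let $W=F\times[-1,1]$, attached to $Y$ along $c\times[-1,1]$,
and let $Y'$ be the closed surface $(Y\setminus c\times(-1,1))\cup F\times\{\pm1\}$.
By (3), $\widetilde{Y}$ extends to a $\pi$-cover of $Y\cup W$,
and $p$ extends to an equivariant map from this cover to $T$ which sends the preimage of
$Y'$ to the vertices.
For each orbit of vertices $v$, embed the preimage of $v$ equivariantly in a contractible
free $\pi_v$-complex, by a mapping cylinder construction.
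This gives a pair $(P',Y')$ whose components are aspherical, with groups $\pi_v$.
The $\pi$-cover of $P'\cup W$ is a tree of contractible spaces,
and restricts to $\widetilde{Y}$ over $Y$.
Thus we may assume that $P=P'\cup W$.

The class $[P]$ induces classes in $H_3(W,\partial W;\Z)$ and $H_3(P',Y';\Z)$.
Their boundaries agree with $[Y]$ on the parts of $\partial W$ and $Y'$ which lie in $Y$.
Every component of $\partial W$ and $Y'$ has such a part,
and so these boundaries are fundamental classes.
In particular, the first class is a fundamental class for the manifold $W$.
For any $\Z[\pi]$-module of coefficients, cap product maps the exact sequence
\[
\dots\to H^i(W,F\times\{\pm1\})\to H^i(P)\to H^i(P')\to\dots
\]
to the exact sequence
\[
\dots\to H_{3-i}(W,c\times[-1,1])\to H_{3-i}(P,Y)\to H_{3-i}(P',Y')\to\dots,
\]
and the squares commute up to sign.
Hence $H^i(P')\cong H_{3-i}(P',Y')$, by the Five Lemma.
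Every $\Z[\pi_v]$-module is a direct summand of the restriction of a $\Z[\pi]$-module,
and so the components of $(P',Y')$ are $PD_3$-pairs.
\end{proof}

The new pairs may have compressible boundary.
The next result is due to Hillman \cite{Hi26}, and strengthens Crisp's
Algebraic Loop Theorem \cite{Cr} in the aspherical case.
We give a proof, since our groups are not yet known to be finitely presentable.
As in \cite[Lemmas 6 and 7]{Hi20}, the point is that duality allows us to extend
derivations from the boundary.

\begin{lemma}
\label{handles}
The pair $(P,Y)$ may be assembled by attaching $1$-handles to copies of $(D^3,S^2)$
and aspherical $PD_3$-pairs with non-empty boundary and one-ended fundamental group.
If $\pi$ is one-ended then the components of $Y$ are aspherical and $\pi_1$-injective.
\end{lemma}

\begin{proof}
For $j>0$ we have $H_j(\widetilde{Y};\Z)\cong H^{2-j}(\pi;\Z[\pi])$, by duality.
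Hence if $\pi=1$ then $Y=S^2$ and $(P,Y)\simeq(D^3,S^2)$,
while if $\pi$ is one-ended then the components of $\widetilde{Y}$ are planes.
In the remaining cases we shall show that the pair splits along a disc whose boundary
is essential in $Y$.
This suffices, by Lemma \ref{cut} and induction on the sum of the squares of the genera of
the components of $Y$.

The groups $H^1(P,Y;\Z[\pi])\cong H_2(\widetilde{P};\Z)$ and
$H^2(P,Y;\Z[\pi])\cong H_1(\widetilde{P};\Z)$ are 0,
and so restriction is an isomorphism from $H^1(P;\Z[\pi])$ to
$H^1(Y;\Z[\pi])=H^1_c(\widetilde{Y};\Z)$.
The group $\pi$ acts minimally and non-trivially on a tree with trivial edge stabilizers.
Choose an equivariant map from $\widetilde{P}$ to this tree whose restriction to
$\widetilde{Y}$ is transverse to the midpoints.
The preimage in $\widetilde{Y}$ of a midpoint is a finite union of circles which embed in $Y$,
and is dual to the restriction of a non-zero class.
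Hence one of these circles, $\tilde{c}$ say, does not bound a disc.
Its image in $Y$ is essential.

Let $\mathcal{R}$ be the set of components of $\widetilde{Y}\setminus\pi\tilde{c}$.
Let $\mathcal{B}$ be the ring of functions $u:\mathcal{R}\to\Z$ such that for any
$R,R'\in\mathcal{R}$ we have $u(gR)=u(gR')$ for all but finitely many $g\in\pi$.
A member of $\mathcal{B}$ which does not jump across any circle defines an element of
$Hom_\pi(H_1(\widetilde{P},\widetilde{Y};\Z),\Z[\pi])=H^1(P,Y;\Z[\pi])=0$,
and so is constant.
The cocycle dual to $\tilde{c}$ extends over $P$, with coefficients $\Z[\pi]$.
On integrating the extension over $\widetilde{P}$,
we obtain $u\in\mathcal{B}$ which jumps from 0 to 1 across $\tilde{c}$
and has no other jumps.

The function $u(1-u)$ has no jumps, and so is 0.
Thus $u$ is the characteristic function of a subset of $\mathcal{R}$.
If $g\not=1$ let $a$ be the value of $u$ along $g\tilde{c}$,
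and let $a'$ be the value of $gu$ along $\tilde{c}$.
Then $(u-a)(gu-a')$ has no jumps, and so is also 0.
Hence the translates of the subset and its complement are nested.
Their tree has one free orbit of edges, since $gu$ determines the circle $g\tilde{c}$.
The map from $\mathcal{R}$ to the vertices extends to a map from $\widetilde{Y}$ to this
tree for which $\tilde{c}$ is the preimage of a midpoint.
Thus the pair splits along a disc.
\end{proof}

We shall use the fact that a minimal, non-trivial action of a surface group on a tree,
without inversions and with cyclic edge stabilizers,
is dual to a system of disjoint essential simple closed curves
\cite[Theorem III.2.6]{MS}.
(For the torus this is clear.)
Note also that an automorphism of order 2 of a surface group has cyclic fixed subgroup.
If the genus is at least 2 this is because a non-trivial involution of the circle at
infinity has at most two fixed points.

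\begin{lemma}
\label{step}
If $\pi$ is one-ended and admissible then $(P,Y)$ splits along some surface $F$,
in such a way that the vertex groups have infinite index in $\pi$.
\end{lemma}

\begin{proof}
The kernel of $H_1(Y;\mathbb{Q})\to H_1(P;\mathbb{Q})$ is self-annihilating for the
intersection form, and each component of $Y$ has positive genus.
Hence there is an epimorphism $\phi:\pi\to\Z$ which is non-trivial on every component.

The double $DP=P\cup_YP$ is aspherical, and $G=\pi_1(DP)$ is a $PD_3$-group
\cite[\S8]{BE}.
Extend $\phi$ to $G$ by means of the folding retraction $G\to\pi$.
We shall call the components of the preimage of $Y$ in the universal cover of $DP$
{\it mirrors}.
They are the edges of a $G$-tree $T'$, which has a vertex $v$ with stabilizer $\pi$.
The mirrors at $v$ are the components of $\widetilde{Y}$.
Let $\nu$ be a normal subgroup of $\pi$ of geometric dimension $\leq2$ with $\pi/\nu$
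locally indicable.
The kernel of $G\to(\pi/\nu)\times\Z$ acts on $T'$ with free edge stabilizers and
with vertex stabilizers of geometric dimension $\leq2$.
Hence it has geometric dimension $\leq2$, and so $G$ is admissible.

Let $\widehat{G}$ be the group of all lifts to the universal cover of the identity and the
reflection of $DP$.
Each mirror $m$ is fixed pointwise by an involution $\sigma_m\in\widehat{G}$.
This centralizes the surface group $G_m$,
and its only fixed point in $T'$ is the midpoint of $m$.
The group $G$ fixes no vertex of $T'$, since $c.d.\pi=2$.
Its minimal subtree is invariant under each $\sigma_m$, and so is all of $T'$.
Hence each mirror determines a pair of half-spaces.

Choose a mirror $m_0$ at $v$ and $\gamma\in G_{m_0}$ with $\phi(\gamma)>0$,
and apply Theorem \ref{embedded}, with $\sigma$ given by conjugation by $\sigma_{m_0}$.
Then $D\cup D\sigma_{m_0}$ is a non-trivial $J$-almost invariant subset of $\widehat{G}$,
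and is crossed by none of its translates, by Lemma \ref{avoid}.
By the Splitting Theorem, $\widehat{G}$ acts minimally and without inversions on a tree $T$,
with one orbit of edges and with an edge $e$ whose stabilizer is commensurable with $J$.
Then $G_e$ preserves the non-trivial set $A_e\subset G$,
and so is a surface group, by Lemma \ref{core}.
The half-space $A_e$ is parallel to $D$ or $D^*$,
and so $e$ lies on the axis of $\gamma$.

We shall say that a mirror $m$ and an edge $e'$ of $T$ {\it meet\/}
if $G_m$ and $G_{e'}$ are linked.
By the remarks at the end of \S2,
this holds if and only if $e'$ lies on the axis in $T$ of an element of $G_m$,
and if and only if $m$ lies on the axis in $T'$ of an element of $G_{e'}$.
Suppose that $m$ and $e'$ meet.
Then $\sigma_m$ commutes with a translation along an axis through $e'$,
and has finite order, so it fixes $e'$.
Hence it normalizes $G_{e'}$.
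It does not centralize $G_{e'}$, since this group has no fixed point in $T'$.
Therefore $G_m\cap G_{e'}$ is cyclic.

It follows that the minimal $G_e$-subtree of $T'$ is dual to a system of curves on a
closed surface.
This subtree contains $m_0$, and so contains $v$.
Let $F$ be the piece of the surface which corresponds to $v$.
Then $\pi_1(F)=G_e\cap\pi=\pi_e$,
and the components of $\partial\widetilde{F}$ are lines, which correspond
$\pi_e$-equivariantly to the mirrors at $v$ that meet $e$.

Similarly, if $m$ is a mirror at $v$ then either $G_m$ fixes a vertex of $T$
or its minimal subtree in $T$ is dual to a system of curves on the corresponding
component of $Y$.
Thus there is a $\pi$-equivariant map $\widetilde{Y}\to T$, transverse to the midpoints,
such that the preimage of the midpoint of $e$ consists of one line in each mirror at $v$
that meets $e$.
Corresponding lines have the same infinite cyclic stabilizer,
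and so this preimage is $\pi_e$-equivariantly homeomorphic to $\partial\widetilde{F}$.
On collapsing all edges of $T$ not in $\pi e$ we obtain a splitting along $F$.
No non-zero power of $\gamma$ fixes a vertex, and so the vertex groups have infinite index.
\end{proof}

\section{realization by 3-manifolds}

It remains to show that repeated cutting terminates.
As for 3-manifolds \cite[Chapter IV]{Ja},
this follows from the bound on the number of non-parallel closed surfaces.

\begin{theorem}
\label{main}
Let $(P,Y)$ be an orientable aspherical $PD_3$-pair such that $\pi_1(P)$ has a normal
subgroup of geometric dimension $\leq2$ with locally indicable quotient.
Then $(P,Y)$ is homotopy equivalent to a compact $3$-manifold pair.
\end{theorem}

\begin{proof}
Every homotopy equivalence of closed surfaces is homotopic to a homeomorphism.
Hence a pair obtained from realizable pairs by attaching $F\times[-1,1]$,
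as in Lemma \ref{cut}, is realizable.

Suppose first that $Y$ is non-empty, and that $(P,Y)$ is not realizable.
By Lemmas \ref{cut}, \ref{handles} and \ref{step} there is an infinite sequence of
non-realizable aspherical pairs $(P_i,Y_i)$, for $i\geq0$,
with non-empty boundaries and one-ended groups $V_i$,
such that $P_{i+1}$ is one of the pieces from which $P_i$ is assembled
and $V_{i+1}$ has infinite index in $V_i$.
Since $V_{i+1}$ is not free, $V_i$ is not virtually a surface group.

Let $G=\pi_1(DP_0)$, let $h=h(G)$ and let $n=2^{2h}$.
After adding collars we may assume that $DP_0\supset P_0\supset\dots\supset P_n$,
where the frontiers $Y_i$ are disjoint bicollared surfaces.
They are $\pi_1$-injective, and so their preimages in the universal cover are dual to a
$G$-tree whose edge stabilizers are surface groups.
Choose nested lifts $\widetilde{P}_0\supset\dots\supset\widetilde{P}_n$,
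and let $T_0\supset\dots\supset T_n=\{v\}$ be the corresponding subtrees.
The stabilizer of $T_i$ is $V_i$, and distinct translates of $T_i$ are disjoint.
The edges leaving $T_i$ have stabilizers in $V_i$, and lie in finitely many $V_i$-orbits.
We orient them away from $T_i$, and use $v$ as the base vertex.

Let $\Pi_i$ be the set of $G$-orbits of parallelism classes of those sets $A_e$,
with $e$ leaving $T_i$, which are half-spaces.
By Lemma \ref{Haken} there are $i<j$ such that $\Pi_i=\Pi_j$.
Let $e$ leave $T_j$.
We claim that $V_i\cap A_e$ is $G_e$-finite.
The set $A_e^*$ contains $V_j$, which is not $G_e$-finite.
So either $A_e$ is $G_e$-finite, and the claim is clear,
or $A_e$ is a half-space.
In the latter case it is parallel to $A_{e'}$, for some edge $e'$ leaving a translate
of $T_i$.
This edge is not in $T_i$, and so $V_i$ lies in $A_{e'}$ or in $A_{e'}^*$.
If $V_i\subseteq A_{e'}$ then $V_j$ lies in the $G_e$-finite set $A_{e'}\setminus A_e$,
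which is impossible.
Hence $V_i\cap A_e\subseteq A_e\setminus A_{e'}$, and the claim follows.

Every element of $G\setminus V_j$ lies in $A_e$ for some $e$ leaving $T_j$.
Hence $V_i$ is $V_j$-finite.
This is a contradiction, since $V_j$ has infinite index in $V_i$.

Now suppose that $Y$ is empty, and let $G=\pi_1(P)$.
The given locally indicable quotient is non-trivial, since $c.d.G=3$,
and so $G$ maps onto $\Z$.
By Theorem \ref{embedded} (with $\sigma=1$), the Splitting Theorem and Lemma \ref{core},
$G$ splits over a surface group $G_e=\pi_1(F)$.
Thus we may assume that $P=P'\cup F\times[-1,1]$, where the components of $P'$ are
aspherical.
The class in $H_2(F;\Z)$ induced by $[P]$ is represented by $1_{A_e}$,
and so is a generator, by Lemmas \ref{H2} and \ref{core}.
The duality argument of Lemma \ref{cut} then shows that the components of
$(P',F\times\{\pm1\})$ are $PD_3$-pairs. (See also \cite[\S8]{BE}.)
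Their groups are admissible, and so they are realizable, by the first part.
Hence so is $P$.
\end{proof}

A connected 3-manifold which is not closed is homotopy equivalent to a 2-complex.
Thus we have the following characterizations.

\begin{cor}
\label{spine}
An orientable aspherical $PD_3$-pair $(P,Y)$ with $Y$ non-empty is homotopy equivalent to a
compact $3$-manifold pair if and only if $P$ is homotopy equivalent to a $2$-complex.
\qed
\end{cor}

\begin{cor}
Let $G$ be an orientable $PD_3$-group and let $\phi:G\to\Z$ be an epimorphism.
Then $G$ is the fundamental group of a closed aspherical $3$-manifold if and only if
$\mathrm{Ker}(\phi)$ has geometric dimension $\leq2$.
\qed
\end{cor}

\section{deficiency and knot groups}

The hypothesis on dimension may be replaced by a count of generators and relators.

\begin{cor}
\label{deficiency}
An orientable aspherical $PD_3$-pair $(P,Y)$ with $Y$ non-empty is realizable
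if and only if $\pi=\pi_1(P)$ has a finite presentation of deficiency
$1-\frac12\chi(Y)$.
\end{cor}

\begin{proof}
Duality gives $\chi(Y)=2\chi(P)$ and $c.d.\pi\leq2$.
A spine of a 3-manifold realizing the pair gives such a presentation.
Conversely, let $Z$ be the 2-complex of such a presentation, so that $\chi(Z)=\chi(P)$.
Since $c.d.\pi\leq2$, the module $\Pi=\pi_2(Z)$ is a direct summand of
$C_2(\widetilde{Z})$,
and $\Z\otimes_\pi\Pi$ has rank $\chi(Z)-\chi(P)=0$.
The Bass Conjecture holds for $\pi$ \cite{Ec},
and so this rank is the Kaplansky trace of the finitely generated projective module $\Pi$.
Hence $\Pi=0$, and so $Z\simeq P$.
Thus Corollary \ref{spine} applies.
\end{proof}

If $T\cong\Z^2$ is a subgroup of $\pi$ then $(\pi,T)$ is an orientable $PD_3$-pair of groups
if the mapping cylinder of $S^1\times S^1\to K(\pi,1)$ is a $PD_3$-pair in the sense of \S1.
This is a condition on the homology and cohomology of the groups alone \cite{BE}.

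\begin{cor}
A group $\pi$ is the group of a non-trivial knot in $S^3$ if and only if
\begin{enumerate}
\item $\pi$ has a finite presentation of deficiency $1$; and
\item $\pi$ has a subgroup $T\cong\Z^2$ such that $(\pi,T)$ is an orientable $PD_3$-pair
and $\pi$ is the normal closure of an element $\mu\in T$.
\end{enumerate}
The knot may then be chosen to have peripheral subgroup $T$ and meridian $\mu$.
\end{cor}

\begin{proof}
The conditions are necessary, by the Wirtinger presentation and
the Sphere and Loop Theorems.
If they hold then $(\pi,T)$ is realized by a compact orientable 3-manifold $M$ with
boundary a torus, by Corollary \ref{deficiency}.
The group $H_1(M;\Z)$ is infinite and is generated by the image of $\mu$,
and so $\mu$ is primitive in $T$.
Dehn filling along $\mu$ gives a closed simply connected 3-manifold,
which is $S^3$, by Perelman's work \cite{MT}.
The core of the filling is the required knot.
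\end{proof}

The group of an aspherical $PD_3$-pair with non-empty boundary always has
cohomological dimension $\leq2$.
By Corollary \ref{spine}, Wall's question for orientable pairs with boundary is
equivalent to the question of whether these groups also have geometric dimension $\leq2$.
We have not settled this.
The obstacle lies in Lemma \ref{tower}, where the tower is built from an
actual 2-complex.
If the conclusion of that lemma holds for the subgroups of all $PD_3$-groups,
without the hypothesis of admissibility,
then the remaining arguments show that every orientable aspherical $PD_3$-pair
whose group has infinite abelianization is realizable.
We have also said nothing about $PD_3$-groups with finite abelianization.

\begin{thebibliography}{Wa67}

\bibitem[Ad]{Ad} Adams, J. F. A new proof of a theorem of W. H. Cockcroft,
J. London Math. Soc. 30 (1955), 482--488.

\bibitem[AR]{AR} Aitchison, I. R. and Rubinstein, J. H.
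Localising Dehn's lemma and the loop theorem in 3-manifolds,
Math. Proc. Cambridge Philos. Soc. 137 (2004), 281--292.

\bibitem[Bi]{Bi} Bieri, R. \textit{Homological Dimension of Discrete Groups},
Queen Mary College Mathematics Notes, London (1976).

\bibitem[BE]{BE} Bieri, R. and Eckmann, B.
Relative homology and Poincar\'e duality for group pairs,
J. Pure Appl. Algebra 13 (1978), 277--319.

\bibitem[BS]{BS} Bieri, R. and Strebel, R. Almost finitely presented soluble groups,
Comment. Math. Helv. 53 (1978), 258--278.

\bibitem[Bo]{Bo} Bowditch, B. H. Planar groups and the Seifert conjecture,
J. Reine Angew. Math. 576 (2004), 11--62.

\bibitem[BKK]{BKK} Bridson, M. R., Kielak, D. and Kudlinska, M.
Stallings's fibring theorem and $PD^3$-pairs, arXiv preprint (2023).

\bibitem[Cr]{Cr} Crisp, J.
An algebraic loop theorem and the decomposition of $PD^3$-pairs,
Bull. London Math. Soc. 39 (2007), 46--52.

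\bibitem[DD]{DD} Dicks, W. and Dunwoody, M. J. \textit{Groups Acting on Graphs},
Cambridge University Press (1989).

\bibitem[Du]{Du} Dunwoody, M. J. The accessibility of finitely presented groups,
Invent. Math. 81 (1985), 449--457.

\bibitem[Ec]{Ec} Eckmann, B. Cyclic homology of groups and the Bass conjecture,
Comment. Math. Helv. 61 (1986), 193--202.

\bibitem[EL]{EL} Eckmann, B. and Linnell, P.
Poincar\'e duality groups of dimension two, II,
Comment. Math. Helv. 58 (1983), 111--114.

\bibitem[EM]{EM} Eckmann, B. and M\"uller, H.
Poincar\'e duality groups of dimension two,
Comment. Math. Helv. 55 (1980), 510--520.

\bibitem[Hi]{Hi} Hillman, J. A. \textit{Poincar\'e Duality in Dimension 3},
second edition, The Open Book Series 3, MSP, Berkeley.

\bibitem[Hi20]{Hi20} Hillman, J. A. $PD_3$-pairs with compressible boundary,
arXiv preprint (2020).

\bibitem[Hi26]{Hi26} Hillman, J. A. Aspherical $PD_3$-pairs, arXiv:2605.00346.

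\bibitem[Ho]{Ho} Howie, J.
On pairs of 2-complexes and systems of equations over groups,
J. Reine Angew. Math. 324 (1981), 165--174.

\bibitem[Iv]{Iv} Ivanov, S. V.
A six-cell counterexample to Wall's D(2) problem and its covers, arXiv:2612.00660.

\bibitem[Ja]{Ja} Jaco, W. \textit{Lectures on Three-Manifold Topology},
CBMS Regional Conference Series 43, Amer. Math. Soc. (1980).

\bibitem[JL]{JL} Jaikin-Zapirain, A. and Linton, M.
On the coherence of one-relator groups and their group algebras,
Ann. of Math. 201 (2025); arXiv:2303.05976.

\bibitem[KK]{KK} Kapovich, M. and Kleiner, B.
Coarse Alexander duality and duality groups,
J. Differential Geom. 69 (2005), 279--352.

\bibitem[KN]{KN} Kar, A. and Niblo, G. A.
Relative ends, $\ell^2$-invariants and property (T),
J. Algebra 333 (2011); arXiv:1003.2370.

\bibitem[Ke]{Ke} Kervaire, M. A. Les n\oe uds de dimensions sup\'erieures,
Bull. Soc. Math. France 93 (1965), 225--271.

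\bibitem[Kr]{Kr} Kropholler, P. H. A group theoretic proof of the torus theorem,
in \textit{Geometric Group Theory, Vol. 1},
London Math. Soc. Lecture Note Series 181 (1993), 138--158.

\bibitem[Lu]{Lu} L\"uck, W.
\textit{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory},
Springer (2002).

\bibitem[MS]{MS} Morgan, J. W. and Shalen, P. B.
Valuations, trees, and degenerations of hyperbolic structures, I,
Ann. of Math. 120 (1984), 401--476.

\bibitem[MT]{MT} Morgan, J. and Tian, G.
\textit{Ricci Flow and the Poincar\'e Conjecture},
Clay Mathematics Monographs 3, Amer. Math. Soc. (2007).

\bibitem[OA1]{OA1} OpenAI. A modulus proof of Cannon's conjecture,
preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI. A counterexample to Wall's D(2) problem,
preprint (2026), github.com/openai/math.

\bibitem[PT]{PT} Peterson, J. and Thom, A.
Group cocycles and the ring of affiliated operators,
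Invent. Math. 185 (2011), 561--592.

\bibitem[SS]{SS} Scott, P. and Swarup, G. A.
Splittings of groups and intersection numbers,
Geom. Topol. 4 (2000), 179--218.

\bibitem[St]{St} Strebel, R.
A remark on subgroups of infinite index in Poincar\'e duality groups,
Comment. Math. Helv. 52 (1977), 317--324.

\bibitem[Wa67]{Wa67} Wall, C. T. C. Poincar\'e complexes: I,
Ann. of Math. 86 (1967), 213--245.

\bibitem[Wa04]{Wa04} Wall, C. T. C. Poincar\'e duality in dimension 3,
Geom. Topol. Monogr. 7 (2004), 1--26.

\end{thebibliography}

\end{document}
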